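\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1.}}

\begin{document}
\title[Stable Self-Similar Blow-up for the Generalized SQG Equation]{Stable Self-Similar Blow-up for the Generalized SQG Equation on the Half-Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the singularity that the generalized SQG equation with small $\alpha>0$ forms at a hyperbolic point on the boundary of the half-plane. For an open set of compactly supported odd initial data, which includes smooth ones, the solution blows up in finite time and converges after rescaling to an exact self-similar profile that does not depend on the datum. It stays bounded in $C^p$ and ends in a cusp of order exactly $p$, where $p=(2+o(1))\alpha/\log\frac1\alpha$. The proof uses no computer assistance. Stability comes from a comparison principle for the limiting dynamic on the boundary.
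\end{abstract}

\maketitle

\section{Introduction and Main Results}

The generalized SQG equation (g-SQG) on the half-plane $\R\times\R^+$ is the active scalar equation
\begin{equation}\label{1.1}
\partial_t\theta+u\cdot\nabla\theta=0
\end{equation}
with velocity
\begin{equation}\label{1.2}
u(t,x):=\int_{\R\times\R^+}\left(\frac{(x-y)^\perp}{|x-y|^{2+2\alpha}}-\frac{(x-\bar y)^\perp}{|x-\bar y|^{2+2\alpha}}\right)\theta(t,y)\,dy,
\end{equation}
where $\bar y:=(y_1,-y_2)$ and $y^\perp:=(y_2,-y_1)$. The values $\alpha=0$ and $\alpha=\frac12$ correspond to the 2D Euler and SQG equations.

Solutions that are odd in $x_1$ have a stagnation point at the origin. Kiselev and \v Sver\'ak \cite{KS} used this geometry, on a disc, to obtain double-exponential gradient growth for the Euler equation. Kiselev, Ryzhik, Yao, and Zlato\v s \cite{KRYZ} showed that it leads to finite time singularities of g-SQG patches (see also \cite{GP,JZ}). Zlato\v s \cite{Z} then proved local well-posedness of \eqref{1.1} and blow-up from smooth data for all $\alpha\in(0,\frac14]$. These singularity proofs argue by contradiction. As is pointed out in \cite{Z}, they do not reveal what the singularity is. In particular, they give neither its rate nor its shape, and they do not decide whether $\theta$ is continuous at the first singular time.

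Such information has been hard to obtain for any incompressible fluid equation. The self-similar singularities of the 3D Euler equation found by Elgindi \cite{E} and by Chen \cite{C} have velocities that are only $C^{1,\gamma}$. The stable singularity of Chen and Hou \cite{CH} for the Boussinesq and Euler equations with a boundary does arise from smooth data, but its proof is computer-assisted. Purely analytic proofs are available for one-dimensional models such as the Hou--Luo model \cite{HL}. Blow-up of smooth SQG solutions on the torus has recently been obtained by Silvestre (we know this result only from the account in \cite{Sad}). For \eqref{1.1} on the half-plane, the work closest to ours is that of Hou, Qin, Sire, and Wu \cite{HQSW}. They construct a self-similar profile for the one-dimensional model obtained by formally ignoring the dependence of $\theta$ on $x_2$. Blow-up for this model had been studied in \cite{DL,HR}.

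We give here a complete description of the singularity for the two-dimensional equation when $\alpha$ is small. We use the following case of \cite[Theorem 1.1(i) and Section 2]{Z}. Let $\mathcal X$ be the space of $\theta\in L^1\cap L^\infty(\R\times\R^+)$ with bounded $\partial_1\theta$ and $\min\{x_2^{1/4},1\}\partial_2\theta$. If $\alpha\in(0,\frac18]$, each $\theta_0\in\mathcal X$ generates a unique maximal solution $\theta\in L^\infty_{\rm loc}([0,T);\mathcal X)$, and $\|\theta(t)\|_{\mathcal X}\to\infty$ as $t\to T$ if $T<\infty$. Moreover, $u_2=0$ on the boundary, and with $z:=\min\{x_2,1\}$,
\begin{equation}\label{1.3}
|\partial_1u_1|+|\partial_2u_2|+z^{2\alpha-1}|\partial_1u_2|+z^{2\alpha}|\partial_2u_1|\le C_\alpha\|\theta\|_{\mathcal X}.
\end{equation}

Let $\mathcal Y$ be the Banach space of $C^2$ functions on the closed half-plane that are odd in $x_1$ and vanish for $|x|\ge1$.

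\begin{theorem}\label{T1}
There is $\alpha_0>0$ such that for each $\alpha\in(0,\alpha_0]$ there are an open set $\mathcal O\subseteq\mathcal Y$ containing $C^\infty$ functions, a number $p\in(0,2\alpha)$, and a continuous function $\Theta_\alpha\not\equiv0$ on the closed half-plane, such that the following hold for every $\theta_0\in\mathcal O$.

(i) The solution blows up at a time $T<\infty$, with $\partial_1\theta(t,0)\to\infty$ as $t\to T$.

(ii) There are functions $\kappa(t)\sim c_1(T-t)^{p/(2\alpha-p)}$ and $\ell(t)\sim c_2(T-t)^{1/(2\alpha-p)}$, with $c_1,c_2>0$, such that
\[
\kappa(t)^{-1}\theta(t,\ell(t)x)\to\Theta_\alpha(x)\qquad\text{as }t\to T,
\]
locally uniformly on the closed half-plane. The limit $\Theta_\alpha$ is the profile of an exact self-similar solution to \eqref{1.1}, and
\[
\lim_{t\to T}(T-t)\,\partial_1u_1(t,0)=-\frac{1-p}{2\alpha-p},\qquad p=\frac{(2+o(1))\,\alpha}{\log(1/\alpha)}\quad\text{as }\alpha\to0.
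\]

(iii) We have $\sup_{t<T}\|\theta(t)\|_{C^p}<\infty$. The uniform limit $\theta(T):=\lim_{t\to T}\theta(t)$ exists, and there is $C'<\infty$ such that $x_1^p/C'\le\theta(T,x_1,0)\le C'x_1^p$ for all small $x_1>0$.
\end{theorem}

{\it Remarks.} 1. So the singularity is a cusp and not a jump. The $C^{p'}$ norm of the solution blows up exactly when $p'>p$. The exponent $p$ is not dictated by scaling, and neither $p$ nor $\Theta_\alpha$ depends on $\theta_0$.
\smallskip

2. The convergence in (ii) holds at a power rate in $T-t$ in a weighted supremum norm (Lemma \ref{L4.1}). The data are described by the explicit inequalities \eqref{2.I1}--\eqref{2.I2}, and they are not assumed to be close to $\Theta_\alpha$.
\smallskip

3. We know of no earlier proof without computer assistance of a stable self-similar singularity, arising from smooth compactly supported data, for an incompressible fluid equation on a smooth domain.
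\smallskip

4. The theorem has three limitations. The number $\alpha_0$ is not explicit, stability is proved only within the odd class, and the boundary is essential. We prove nothing about \eqref{1.1} on the whole plane.
\medskip

The small parameter acts as follows. In similarity variables, the vertical speed near the origin is larger than the horizontal one by a factor of order $\alpha^{-1}\log\frac1\alpha$. Any dependence on $x_2$ is therefore swept out of the core. The same effect was used by Chen \cite{C} to lift a one-dimensional profile to the axisymmetric Euler equation, where he obtained stability of finite codimension. As $\alpha\to0$, our core dynamic becomes
\begin{equation}\label{1.4}
\partial_\tau F+(1+G[F])\,x\partial_xF=F,\qquad G[F](x):=\int_0^\infty F(xz)\left(\frac4z-2\log\left|\frac{1+z}{1-z}\right|\right)dz
\end{equation}
for $x>0$. This equation is nonlocal, has no small parameter, and we know no formula for its profile. Our key observation is that it is order-preserving in a suitable unknown. For an increasing $F$ with $F(0)=0$ and $F'(0)=1$, let
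\begin{equation}\label{1.5}
\zeta(\vt):=\log\frac{F(x)}{xF'(x)}\qquad\text{at the point $x$ where }F(x)=\vt.
\end{equation}
Raising $\zeta$ anywhere raises its time derivative everywhere. This yields the following rigidity result, in which $j(\vt):=\min\{\vt,1\}^{1/2}$.

\begin{theorem}\label{T2}
(i) There is exactly one $C^1$ solution to \eqref{1.4} on $\R\times\R^+$ that is increasing in $x$, has $F(\tau,0)=0$ and $\partial_xF(\tau,0)=1$, and satisfies
\begin{equation}\label{1.6}
\max\{0,4\vt-C\}\le\zeta(\tau,\vt)\le4\vt+j(\vt)
\end{equation}
for some $C$ and all $(\tau,\vt)\in\R\times\R^+$. It is a stationary solution $F_*$.

(ii) Let $g$ be continuous on $(-\infty,0]\times\R^+$ and solve, along characteristics,
\begin{equation}\label{1.7}
\partial_\tau g+(1+G[F_*])\,x\partial_xg=g-G[g]\,xF_*'.
\end{equation}
If $|g|\le Ce^{-\tau/10}\min\{x^{5/4},(1+\log_+x)^{1/4}\}$, then $g\equiv0$.
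\end{theorem}

Our proof also shows that $\Theta_\alpha(x)\to F_*(x_1)$ for $x_1>0$ as $\alpha\to0$. Several of our tools are borrowed. The main term of the velocity in Lemma \ref{L2.1} is that of \cite{KS}, and the different treatment of tangential and normal derivatives follows \cite{Z}. Monotonicity of $F(x)/x$ was used to construct profiles in \cite{HQWW,HQSW}. Comparison with time shifts is a form of the sliding method \cite{BN}. Deducing stability from a Liouville theorem by compactness is the strategy of \cite{MZ}.

\hd{Organization of the Paper} We prove Theorem \ref{T1}(i) in Section \ref{S2}, by finding a trapping region for the rescaled equation. Theorem \ref{T2} is proved in Section \ref{S3}. Section \ref{S4} shows that any two trapped solutions approach each other exponentially, and deduces Theorem \ref{T1}(ii,iii).

\section{Proof of Theorem \ref{T1}(i)}\label{S2}

Let $\beta:=2\alpha$, which is always assumed small enough. The constants $c,C$ and those implicit in $\ls$, $\approx$, and $O(\cdot)$ are universal unless stated otherwise, and $o(1)$ refers to $\beta\to0$. On $\Omega:=\R^+\times\R^+$ we write
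\[
R:=|x|,\qquad m:=x_2/x_1,\qquad D_i:=x_i\partial_i .
\]
A function $g$ on $\Omega$ is extended oddly across both axes. Its velocity \eqref{1.2} is $U=(-\psi_2,\psi_1)$, where $\psi:=\beta^{-1}|\cdot|^{-\beta}*g$ and subscripts on $\psi$ denote derivatives. For unbounded $g$ we add the four reflections of the kernel before integrating. Let
\[
v_1:=-\frac{U_1}{x_1},\qquad v_2:=\frac{U_2}{x_2},\qquad \mu(R):=4(2+\beta)\int_{\Omega\cap\{|y|>R\}}\frac{y_1y_2}{|y|^{4+\beta}}\,g(y)\,dy,\qquad\lambda:=\mu(0).
\]

\begin{lemma}\label{L2.1}
Let $A>0$ be non-decreasing, with $A(R)R^{-3/2}$ non-increasing and $A(R)R^{-1-\beta}$ integrable on $\R^+$. Let $r:=A(R)R^{-\beta}$ and $S_R:=\{m\le1,\ R/2\le|x|\le R\}$.

(i) If $|g|\le A(R)(1+m^{1/2})$, then
\[
|v_1-\mu(R)|\ls r(1+m^{1/2+\beta}),\quad |v_2-\mu(R)|\ls r(1+m^{-1/6}),\quad [v_1]_{C^{5/6}(S_R)}\ls rR^{-5/6}.
\]

(ii) If $|g|\le A(R)m^{1/2}$, then $|D_1v_1(R,0)|\ls r$.

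(iii) Let $|g|+|D_1g|\le A(R)(1+m^{1/8})$ and $|D_2g|\le\eps A(R)m^{1/2}$, with $\eps\le1$. Then $|v_i-\mu(R)|+|D_iv_i|\ls r$ for $i=1,2$, and
\begin{align*}
&|D_1v_1(x)-D_1v_1(x_1,0)|+|D_2v_1|\ls rm^{5/6},\qquad |D_1v_2|\ls rm^{-1/6}&&\text{if }m\le1,\\
&|D_1v_1|\ls rm^{-1/3},\qquad|D_1v_2|\ls rm^{-5/6},\qquad|D_2v_1|\ls r(m^{1/6}+\eps m^{1/2+\beta})&&\text{if }m\ge1.
\end{align*}
\end{lemma}

\begin{proof}
By scaling assume $R=A(1)=1$. Let $S$ be $S_1$ if $m\le1$, and its reflection across the diagonal otherwise. Let $\chi$ be a smooth cutoff, even in both variables, equal to $1$ near $S$, and supported in $B_2(0)$ away from the axis that $S$ does not meet.

The stream function of $(1-\chi)g$ differs from $\mu(1)x_1x_2$ by a function bounded in $C^4$ near $S$. Indeed, the part of $g$ in $B_3(0)$ has bounded $L^1$ norm. The remaining part contributes bounded derivatives of order four, and by symmetry $x_1x_2$ is the only monomial of degree at most three in its Taylor expansion at $0$. So it suffices to estimate the contribution of $\chi g$.

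If $|h|\le|y_i|^{-\nu}$ is supported in $B_2(0)$ and $\nu\in\{\frac18,\frac12\}$, then $\int_{B_s(x)}|h|\ls s^{2-\nu}$. A dyadic decomposition then bounds the velocity of $h$ in $C^{1-\nu-\beta}$. Applying this to $h=\chi g$ gives (i), because $U_i=0$ when $x_i=0$. Claim (ii) holds because $|x-y|^{-2-\beta}y_2^{1/2}$ is locally integrable when $x_2=0$.

For (iii) we use
\[
D_1v_1=\psi_{12}-\frac{\psi_2}{x_1},\qquad D_2v_1=\frac{x_2\psi_{22}}{x_1},\qquad D_1v_2=\frac{x_1\psi_{11}}{x_2},\qquad D_2v_2=\psi_{12}-\frac{\psi_1}{x_2},
\]
and the fact that $\psi_2/x_1$ and $\psi_1/x_2$ are averages of $\psi_{12}$ over segments that end on the axes. Let $m\le1$. The above bound for $h=\partial_1(\chi g)$ controls $\psi_{11}$ and $\psi_{12}$ in $C^{5/6}$. Hence $|\psi_{11}|\ls x_2^{5/6}$, as $\psi_{11}$ is odd in $x_2$. Splitting the singular integral for $\psi_{22}$ at $|x-y|=x_2/2$, and using the gradient bound on the inner part, gives $|\psi_{22}|\ls x_2^{-1/6}$.

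If $m\ge1$, take $h=g\partial_2\chi$ and $h=\chi\partial_2g$. This bounds $\psi_{12}$ in $C^{1/3}$ and gives $|\psi_{22}|\ls x_1^{5/6}+\eps x_1^{1/2-\beta}$. Splitting at $|x-y|=x_1/2$ gives $|\psi_{11}|\ls x_1^{-1/6}$. All the claims follow.
\end{proof}

If $g(x)=f(x_1)$ on $\Omega$, integration in $y_2$ yields
\[
U_1(x,0)=-\frac2\beta\int_0^\infty f(y)\left(|x-y|^{-\beta}-(x+y)^{-\beta}\right)dy .
\]
Therefore $-D_1v_1(x,0)=\Gamma_\beta[f](x):=x^{-\beta}\,{\rm p.v.}\!\int_0^\infty f(xz)k_\beta(z)\,dz$, where
\[
k_\beta(z):=2\left(\frac{{\rm sgn}(1-z)}{|1-z|^{1+\beta}}-\frac1{(1+z)^{1+\beta}}+\int_{|1-z|}^{1+z}\frac{ds}{s^{1+\beta}}\right).
\]
This kernel is positive on $(0,1)$. It is negative on $(1,\infty)$ by convexity of $s^{-1-\beta}$, and $|k_\beta(z)|\approx z^{-3-\beta}$ for $z\ge2$. Direct integration gives ${\rm p.v.}\int k_\beta=\frac4{1-\beta}$ and ${\rm p.v.}\int zk_\beta=0$. So
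\begin{align}
x^\beta\Gamma_\beta[f](x)&=\int_0^\infty\big(f(xz)-zf(x)\big)k_\beta(z)\,dz\label{2.Ga}\\
&=\frac{4f(x)}{1-\beta}+\int_0^\infty\big(f(xz)-f(x)\big)k_\beta(z)\,dz.\label{2.Gb}
\end{align}
These formulas also make sense for $\beta=0$.

\hd{The rescaled equation} Let $\theta_0\in\mathcal Y$ with $\partial_1\theta_0(0)>0$. The solution stays odd by uniqueness. Since $\partial_1u$ is the velocity of the bounded function $\partial_1\theta$, it is $C^{1/2}$ up to the boundary. Also, $u$ is $C^1$ in $x$ in the open half-plane. Hence $\theta$ and its boundary trace are $C^1$, and we can differentiate \eqref{1.1} along trajectories. Define $\tau(t)$, $\ell$, and $\Theta$ by
\[
\tau(0)=0,\qquad\frac{d\tau}{dt}=e^{-\tau}\ell^{-\beta},\qquad\ell:=\frac{e^{-\tau}}{\partial_1\theta(t,0)},\qquad\Theta(\tau,x):=e^\tau\theta(t,\ell x).
\]
From now on $v_i,\mu,\lambda$ are those of $\Theta(\tau)$. Then $\frac d{d\tau}\log\ell=-1-\lambda$ and
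\begin{equation}\label{2.eq}
\partial_\tau\Theta+V_1D_1\Theta+V_2D_2\Theta=\Theta,\qquad V_1:=1+\lambda-v_1,\quad V_2:=1+\lambda+v_2 .
\end{equation}
A dot denotes the derivative along trajectories, so that $\dot x_i=V_ix_i$ and $\dot m=(v_1+v_2)m$. The functions $P:=D_1\Theta$ and $Q:=D_2\Theta$ satisfy
\begin{equation}\label{2.PQ}
\dot P=P(1+D_1v_1)-QD_1v_2,\qquad\dot Q=Q(1-D_2v_2)+PD_2v_1 .
\end{equation}
Let $f(\tau,x):=\Theta(\tau,x,0)$ and $\Gamma(\tau,x):=D_1V_1(\tau,x,0)$. We have $\partial_xf(\tau,0)=1$. If $\vt:=f(\tau,x)$ and $\zeta$ is defined from $f$ by \eqref{1.5}, then on the boundary
\begin{equation}\label{2.zeta}
\dot\vt=\vt,\qquad\dot\zeta=\Gamma .
\end{equation}

\hd{The trapping region} Let
\[
L:=\tfrac14\log\left(\tfrac1\beta\log\tfrac1\beta\right),\qquad K:=L^{1/4},\qquad R_\beta:=e^{M/\beta},\qquad R_*:=e^{1/\beta^2},
\]
so that $e^{4L}\approx L/\beta$. The universal constants $M\ge1$ and $\eta\in(0,\frac12]$ will be fixed in Lemma \ref{L2.2}. We call $\{R\le R_\beta\}$ the near zone and $\{R\ge R_\beta\}$ the far zone. Our weights are
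\[
E(R):=\min\{R^{3/4},R^{\beta/8}\},\quad\rho(R):=L\min\{R^{1/2},R^{-\beta/2}\},\quad\gamma(R):=\beta+\frac1{1+\log_+R}.
\]
The bootstrap hypotheses are
\begin{equation}\label{H1}
|P|\le K\gamma E\,(1+m^{1/8}),\qquad|P|\le Kx_1^\beta\rho/L,\qquad|Q|\le K\beta E\,m^{1/2}\qquad\text{on }\Omega,
\end{equation}
together with the following. For $x\in(0,R_*]$ we have $f(x)>0$, and if also $\vt=f(x)\le L$, then $f'(x)>0$ and
\begin{equation}\label{H2}
\max\{-\beta^{1/2}j(\vt),\ \eta\vt-2,\ 4\vt-K\}\le\zeta\le4\vt+j(\vt).
\end{equation}

\begin{lemma}\label{L2.2}
Assume \eqref{H1} and \eqref{H2} at some time.

(a) The function $f$ increases from $0$ to $L$ on an interval $[0,x_L]\subseteq[0,R_\beta]$, where
\begin{equation}\label{2.log}
\log_+x\ls e^{4\vt}/(1+\vt).
\end{equation}
Also $f\ge L$ on $[x_L,R_*]$, and $|f(x)|\le2x$ for all $x$. Lemma \ref{L2.1}(iii) applies to $\Theta$, with $r\ls\rho$ and $\eps\ls K\beta/L$.

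(b) We have $\lambda=(4+o(1))L/\beta$. In the near zone $v_i\approx L/\beta$. In the far zone $|v_i|\ls\rho/\beta$, $|v_i|\le\lambda/100$, and $v_i\ge-\min\{C\rho,L/100\}$.

(c) We have $|\Gamma-\Gamma_\beta[f]|\ls K\beta j(x)$, and $\Gamma\ge cL$ on $[x_L,R_\beta]$. On $(0,x_L]$,
\begin{gather}
\max\{0,\vt(4-\omega(\vt))\}-CK\beta j(\vt)\le\Gamma\le4\vt+CK\beta(\vt+j(\vt)),\label{2.G1}\\
\Gamma\ge2\eta\vt\qquad\text{if }\vt\ge1/\eta,\label{2.G2}
\end{gather}
where $\omega(\vt):=C\big(e^{-c\vt}+\beta e^{4\vt}/(1+\vt)\big)$ satisfies $\int_0^L\omega\ls1$.

(d) We have $V_1(x,0)\ge1-o(1)$ for $x\le R_\beta$, and $V_1(x,0)\ge c\log x\log\log x$ for $C\le x\le R_\beta$. In the near zone $V_1\ge-CL$, and $V_1=1+O(\rho)$ when $R\le1$.
\end{lemma}

\begin{proof}
(a) We have $d\log x=e^\zeta d\vt/\vt$ and $f'(0)=1$. So \eqref{H2} gives \eqref{2.log}, and $f$ reaches $L$ at a point $x_L$ with $e^{-K}/\beta\ls\log x_L\ls1/\beta$. We take $M$ so large that $x_L\le R_\beta$. Also $\vt\le2x$, and $\vt\approx x$ while $\vt\le3/\eta$. Since $f'>0$ wherever $f\le L$, we get $f\ge L$ on $[x_L,R_*]$. For $x\ge x_L$, \eqref{H1} gives $|xf'|\ls K\gamma E\ls\beta^{1/2}(x/x_L)^{\beta/8}$, and so
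\begin{equation}\label{2.f}
|f(x)-L|\ls K^2E(x),\qquad|f(x)|\le L(x/x_L)^{1/2}\qquad(x\ge x_L).
\end{equation}
Integrating \eqref{H1} along segments parallel to the axes gives
\begin{equation}\label{2.h}
|\Theta(x)-f(x_1)|\ls K\beta Em^{1/2},\qquad|\Theta(x)-f(R)|\ls K\gamma E(1+m^{1/8}).
\end{equation}
Hence we can take $A=CLE$ in Lemma \ref{L2.1}(iii).

(b) By \eqref{2.h},
\[
\mu(R)=(4+2\beta)\int_R^\infty\frac{f(s)}{s^{1+\beta}}\,ds+O\left(K\int_R^\infty\frac{\gamma(s)E(s)}{s^{1+\beta}}\,ds\right).
\]
The error is $O(KL)$ for all $R$, and it is $O(\rho)$ in the far zone. By \eqref{2.log} we have $f(s)\ge\frac14\log\log s-C$ on $[e,x_L]$. This and \eqref{2.f} give the value of $\lambda$. They also give $\mu\approx L/\beta$ in the near zone and $|\mu|\ls\rho/\beta$ in the far zone. As $f>0$ on $(0,R_*]$, the main term is at least $-CL\beta^{-1}\max\{R,R_*\}^{-7\beta/8}$, which exceeds $-C\rho$ in the far zone. Now use $v_i=\mu+O(\rho)$. In the far zone $\rho\le Le^{-M/2}$, and the constants in our far zone bounds do not depend on $M$. So the remaining claims hold if $M$ is large.

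(c) The first claim is Lemma \ref{L2.1}(ii) applied to $\Theta-f(x_1)$. For $x\in[x_L,R_\beta]$, the integral in \eqref{2.Gb} is $O(K)$ by \eqref{H1}, so $\Gamma\ge cL$. Let now $x\le x_L$. Then $x^{-\beta}\ge c$, with $c$ independent of $\eta$.

The integrand in \eqref{2.Gb} is non-positive for $xz\le R_*$, and the remaining $z$ contribute $O(\beta x^\beta j(x))$. This and $x\ge\vt/2$ give the upper bound in \eqref{2.G1}.

Let $n(y):=f(y)/y$, so that the integrand in \eqref{2.Ga} is $xz(n(xz)-n(x))k_\beta(z)$. By \eqref{H2},
\[
yn'(y)/n(y)=e^{-\zeta}-1\le C\beta^{1/2}\min\{y^{1/2},y^{-1}\}\qquad\text{on }(0,x_L],
\]
and $n(y)\le n(x_L)$ for $y\ge x_L$. So the negative part of this integrand has integral $O(\beta^{1/2}\vt j(\vt))$. Next, $e^{-\zeta}\le\frac12$ where $3/\eta\le f\le L$. With \eqref{2.f}, this shows that $f(y)\ls y^{1/2}$ for all $y$, and that $f(xz)\le3\vt z^{1/2}$ for $z\ge1$ if $\vt\ge1/\eta$. Hence the integrand is at least $\frac12\vt z|k_\beta(z)|$ for $z\ge36$ if $\vt\ge1/\eta$, and for $z\ge C/x$ if $\vt\le1/\eta$.

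In the first case we get $\Gamma\ge c_0\vt$ with $c_0$ independent of $\eta$. We fix $\eta:=\frac12\min\{c_0,1\}$, which gives \eqref{2.G2}. In the second case we get
\begin{equation}\label{2.G3}
\Gamma_\beta[f](x)\ge cx^2-C\beta^{1/2}x^{3/2-\beta}\ge-C\beta x^{1/2}.
\end{equation}

It remains to prove the lower bound involving $\omega$, and we may assume $\vt\ge3/\eta$. By \eqref{H2}, $yf'(y)\ls e^{-c\vt}$ wherever $\vt/2\le f(y)\le L$. Hence $|f(xz)-\vt|\ls e^{-c\vt}|\log z|$ for all $z\le x_L/x$. (If $f(xz)<\vt/2$, this holds because the right-hand side is then at least $c\vt$.) With the bound on $f'$ beyond $x_L$, this shows that the integral in \eqref{2.Gb} is $O(e^{-c\vt})$. Finally, $x^{-\beta}\ge1-\beta\log_+x$, and \eqref{2.log} applies.

(d) The first two claims follow from $V_1(x,0)=1+\int_0^x\Gamma\,dy/y$, (c), and \eqref{2.log}. The other two follow from $V_1=1+\lambda-\mu(R)+O(\rho)$, because $V_1(x)=V_1(R,0)+O(\rho)$, and $|\lambda-\mu(R)|\ls\rho$ for $R\le1$.
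\end{proof}

\hd{The initial data} Fix a large universal $C_0$. We call $\theta_0$ admissible if $\Theta(0,\cdot)$ satisfies \eqref{H1} with $C_0$ in place of $K$, as well as
\begin{equation}\label{2.I1}
|\partial_1\Theta-1|\le C_0R^{1/2}\ \text{ if }R\le2,\qquad|P|\le C_0\Theta e^{-4\min\{\Theta,L\}}\ \text{ if }m\le1,\ R\le R_\beta,
\end{equation}
and if the boundary hypothesis holds with \eqref{H2} replaced by
\begin{equation}\label{2.I2}
\max\{-\tfrac14\beta^{1/2}j(\vt),\ 4\vt-5\}\le\zeta\le4\vt+\tfrac14j(\vt).
\end{equation}

To construct such data, let $F^0$ be the smooth odd function with $(F^0)'(0)=1$ and $\zeta(\vt)=4(\sqrt{1+\vt^2}-1)$. Then $0\le y(F^0)'(y)\ls\min\{y,(1+\log_+y)^{-1}\}$ for $y>0$. After enlarging $M$, we have $L+1\le F^0\ls L$ on $[R_\beta,2R_\beta]$. Let $n_0$ be smooth, with $0\le n_0'\le1$, $n_0(R)=R$ for $R\le R_\beta$, and $n_0$ constant for $R\ge2R_\beta$. Let $\chi_0$ be a smooth cutoff equal to $1$ on $[0,1]$, and put
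\[
\Theta^0(x):=F^0\big(x_1n_0(R)/R\big)\,\chi_0(R/R_*).
\]
In the near zone $\Theta^0=F^0(x_1)$, and all the conditions are immediate. In the far zone, the argument $y$ of $F^0$ is comparable to $R_\beta x_1/R$. Therefore
\[
y(F^0)'(y)\ls\min\{\beta(1+\log(R/x_1)),\,(x_1/R)^\beta\}.
\]
The operator $D_i$ applied to a radial function produces the factor $x_i^2/R^2$, and $L\le\beta R_*^{\beta/8}$. So \eqref{H1} holds with a universal constant.

All the conditions survive perturbations $\phi$ that are odd in $x_1$, supported in a fixed ball, and small in $C^2$. Indeed, then $\partial_1\phi(x)-\partial_1\phi(0)=O(|x|)$ and $\partial_2\phi=O(x_1)$, with small constants. So the interior $\mathcal O$ of the set of admissible data in $\mathcal Y$ contains $\Theta^0(\Lambda\,\cdot)$ for large $\Lambda$.

\begin{lemma}\label{L2.3}
Let $\theta_0$ be admissible and assume \eqref{H1} and \eqref{H2} on $[0,\tau_1]$. Then on this interval \eqref{H1} holds with a universal constant in place of $K$, we have $|P|\ls R$ when $m\le1$ and $R\le1$, and \eqref{H2} improves to
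\begin{equation}\label{2.imp}
\max\{-\tfrac12\beta^{1/2}j(\vt),\ \eta\vt-\tfrac32,\ 4\vt-C\}\le\zeta\le4\vt+\tfrac12j(\vt).
\end{equation}
\end{lemma}

\begin{proof}
Boundary trajectories move to the right and $\vt$ increases along them. So the set where \eqref{H2} is required is backward invariant. By \eqref{2.zeta}, $d\zeta/d\vt=\Gamma/\vt$ along a trajectory. Integrating \eqref{2.G1} from the initial time gives the upper bound in \eqref{2.imp} and the bound $\zeta\ge4\vt-C$. As $\Gamma<0$ only when $\vt\le1/\eta$, it also gives the first lower bound. That bound and \eqref{2.I2} yield $\zeta\ge\eta\vt-\frac32$ when $\vt\le1/\eta$ or $\tau=0$, and \eqref{2.G2} propagates this inequality.

We turn to $\Omega$, and let $\check m:=\min\{m,1/m\}$. Lemma \ref{L2.1}(iii), the first two bounds in \eqref{H1}, and $K^2\le L$ give
\begin{equation}\label{2.src}
|QD_1v_2|\ls\rho\,\check m^{1/3}\frac{|Q|}{m^{1/2}},\qquad|PD_2v_1|\ls\rho\,m^{1/2}\left(\frac{|P|}{1+m^{1/8}}+\beta E\right).
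\end{equation}
The far zone is forward invariant. In the near zone $\dot m/m\approx L/\beta$ and $\rho\le L$, so there
\begin{equation}\label{2.sweep}
\int\rho\,\check m^{1/4}\,d\tau\ls\beta
\end{equation}
along any trajectory. Each trajectory therefore passes through the following three stages in order, possibly skipping some of them.

{\it Stage 1: near zone, $m\le1$.} Let $a:=P/\Theta$. While $x_1\le\beta$, we have $V_1=1+O(\rho)=1+o(1)$. So $\int\rho\,d\tau\ls L\beta^{1/2}$, and the level $x_1=\beta$ is crossed only upward. Then \eqref{2.eq}, \eqref{2.PQ}, \eqref{2.src}, and \eqref{2.I1} show that $\Theta/x_1$ and $P/x_1$ equal $1+O(\beta^{1/3})$ while $x_1\le\beta$. When $x_1\ge\beta$ we have $f(x_1)\ge c\beta^{1/4}E$. By \eqref{2.h}, we conclude that throughout this stage
\begin{equation}\label{2.rel}
\Theta=f(x_1)\big(1+O(\beta^{1/3})\big).
\end{equation}

Let $\tau_0$ be the first time with $x_1\ge\beta$. Since $\dot\Theta=\Theta$ and $\Theta\ls L$, the rest of the stage lasts a time $O(\log\frac1\beta)$. During it
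\[
\dot a=-a\big(\Gamma(x_1)+O(\rho m^{5/6})\big)+O(K\beta^{3/4}\rho m^{1/3}).
\]
So \eqref{2.sweep} and $\Gamma\ge-CK\beta$ give
\begin{equation}\label{2.a}
a(\tau)=a(\tau_0)\exp\left(-\int_{\tau_0}^\tau\Gamma(x_1)\,d\tau'+O(\beta)\right)+O(K\beta^{7/4}).
\end{equation}
By \eqref{2.rel} and Lemma \ref{L2.2}(c), $\Gamma(x_1)\ge\Theta(4-C\omega(\Theta))-\beta^{1/4}$ if $\Theta\le L-1$, and $\Gamma(x_1)\ge0$ otherwise. Since $d\tau=d\Theta/\Theta$, it follows from \eqref{2.I1} that $|a|\ls e^{-4\min\{\Theta,L\}}$. Now \eqref{2.log} gives $|P|\ls\gamma\min\{R,1\}$, which implies all the claims about $P$ in this stage.

{\it Stage 2: near zone, $m\ge1$.} Here $x_2\approx R$, $\lambda\le V_2\ls\lambda$, and
\[
|\dot P-P|\ls\rho m^{-1/3}(|P|+K\beta E).
\]
The weights $E(x_2)$ and $Z:=x_1^\beta\min\{x_2^{1/2},x_2^{\beta/8}\}$ both grow at an exponential rate at least $\beta\lambda/8-C\beta L\ge1$. Also $E\ls Zm^\beta$ and $Z\approx x_1^\beta\rho/L$. So by \eqref{2.sweep}, each of $|P|/E$ and $|P|/Z$ is at most $C$ times its value at the start of the stage, plus $O(K\beta^2)$. This gives the second bound on $P$. If $R',m'$ are the values of $R,m$ at the start of the stage, then
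\[
\gamma(R')\ls\gamma(R)\big(1+|\log(R/R')|\big)\ls\gamma(R)\big(1+\log(m/m')\big),
\]
which gives the first.

Let $\hat Q:=|Q|/(\beta Em^{1/2})$. In both stages the denominator grows at a rate at least $cL/\beta$. So \eqref{2.PQ}, \eqref{2.src}, and the improved bound on $P$ give $\frac d{d\tau}\hat Q\le-c\beta^{-1}L\hat Q+C\beta^{-1}L$. Hence $\hat Q\ls1$ in the near zone.

{\it Stage 3: far zone.} Here $0.98\lambda\le V_i\le1.02\lambda$, so $\int\rho\,d\tau\ls1$. The weights $E$ and $x_1^\beta R^{-\beta/2}$ grow at a rate at least $cL\ge1$. Also $\dot m/m\ge-C\rho$ and $\gamma\approx\beta$. With $\hat P:=|P|/(\beta E(1+m^{1/8}))$, we obtain
\[
\tfrac d{d\tau}(\hat P+\hat Q)\le C\rho\,(\hat P+\hat Q+1).
\]
So $\hat P+\hat Q\ls1$. Then $\tilde P:=|P|x_1^{-\beta}R^{\beta/2}$ satisfies $\frac d{d\tau}\tilde P\le C\rho(\tilde P+\beta)$, so also $\tilde P\ls1$.
\end{proof}

\hd{Closing the argument} In this paragraph and the next, constants may depend on $\beta$, on $\theta_0$, and on the length of the time interval. Suppose $\Theta$ is bounded in $\mathcal X$ on an interval. By \eqref{1.3}, the quantities $\log x_i$, $\partial_1\Theta$, and $x_2^{1/4}\partial_2\Theta$ have bounded derivatives along trajectories in the support, and $|\Gamma|\le Cx^{1/2}$. On this bounded set, $x_1$ is dominated by both weights for $P$ in \eqref{H1}, and $x_2^{3/4}$ is dominated by the weight for $Q$. So the improved bounds at one time imply \eqref{H1} and \eqref{H2} slightly later. Hence Lemma \ref{L2.3} holds as long as the solution exists.

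Assume that $\tau$ stays bounded as $t\to T$. Then $T<\infty$, because $dt/d\tau=e^\tau\ell^\beta$ is bounded. The $V_i$ and the support of $\Theta$ are also bounded. Since $E\check m^{1/3}\le Cx_1^{1/3}$, \eqref{2.PQ} and \eqref{2.src} give $|P|\le Cx_1^{1/3}$. So $\Theta$ is uniformly $C^{1/3}$ in $x_1$. In the integral over the half-plane that gives $\psi_{11}(x)$, we may replace $\Theta(y)$ by $\Theta(y)-\Theta(x_1,y_2)$. Its kernel is at most $C\min\{|x-y|^{-2-\beta},x_2|x-y|^{-3-\beta}\}$, so $|\partial_1U_2|\le Cx_2^{1/4}$. Lemma \ref{L2.1}(iii) bounds $\partial_1U_1=-\partial_2U_2$ and gives $|\partial_2U_1|\le Cx_2^{-1/6}$. Gronwall's inequality now bounds $|\partial_1\Theta|+x_2^{1/4}|\partial_2\Theta|$. Thus $\theta$ stays bounded in $\mathcal X$, a contradiction.

So $\Theta$ exists for all $\tau\ge0$. Since $\beta\lambda\ge3L$, we get $T=\int_0^\infty e^\tau\ell^\beta d\tau<\infty$ and $\partial_1\theta(t,0)=e^{-\tau}/\ell\to\infty$. This proves Theorem \ref{T1}(i).

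Below, an {\it orbit} is any function $\Theta(\tau'+\cdot)$ with $\tau'\ge0$ and $\theta_0\in\mathcal O$. Orbits satisfy the conclusions of Lemmas \ref{L2.2} and \ref{L2.3} at all times.

\section{Proof of Theorem \ref{T2}}\label{S3}

Write $D:=x\partial_x$, and note that $DG[F]=\Gamma_0[F]$. An increasing $F$ with $F'(0)=1$ is determined by its $\zeta$, so we can define $\mathcal G[\zeta](\vt):=\Gamma_0[F](x)$ at the point where $F(x)=\vt$. As in \eqref{2.zeta}, equation \eqref{1.4} implies
\[
\partial_\tau\zeta+\vt\partial_\vt\zeta=\mathcal G[\zeta]
\]
along characteristics. Since $k_0$ has the sign of $1-z$, formula \eqref{2.Gb} becomes
\begin{equation}\label{3.G}
\mathcal G[\zeta](\vt)=4\vt-\int_0^\infty|F(xz)-\vt|\,|k_0(z)|\,dz .
\end{equation}
A larger $\zeta$ means a flatter $F$, and hence a larger $\mathcal G[\zeta]$. We need a quantitative form of this.

Let $\zeta,\tilde\zeta\ge0$ and $\zeta\le\tilde\zeta+\delta$ on $\R^+$, with $\delta\ge0$, and let $F(x)=\tilde F(\tilde x)=\vt$. Since $d\log x=e^\zeta d\vt/\vt$, we have $|F(xz)-\vt|\ge|\tilde F(\tilde xz^{e^{-\delta}})-\vt|$. Also $D\tilde F(\tilde xz)\le\tilde F(\tilde xz)\le\vt\max\{z,1\}$, because $\tilde\zeta\ge0$. So \eqref{3.G} yields
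\begin{equation}\label{3.cmp}
\mathcal G[\zeta](\vt)-\mathcal G[\tilde\zeta](\vt)\le\delta\vt\int_0^\infty\max\{z,1\}\,|\log z|\,|k_0(z)|\,dz\le C\delta\vt .
\end{equation}

\hd{Uniqueness} Let $\zeta,\tilde\zeta$ come from two solutions as in (i). For $t,y>0$ let $Z(t,y):=\zeta(\log t,ty)$, and define $\tilde Z$ similarly. The function associated with $Z(t,\cdot)$ is $t^{-1}F(\log t,t\,\cdot)$. Hence $\partial_tZ=\mathcal G[Z]$, and this equation is autonomous. Fix $t_0>0$ and let
\[
\delta(t):=\sup_{y>0}\big(Z(t,y)-\tilde Z(t+t_0,y)\big)_+ .
\]
By \eqref{1.6}, the difference is negative for $y\ge y_0:=(C+1)/t_0$, and $\delta(t)\to0$ as $t\to0$. Then \eqref{3.cmp} gives $\delta(t)\le Cy_0\int_0^t\delta$, so $\delta\equiv0$. Taking $t_0\to0$ gives $Z\le\tilde Z$, and equality follows by symmetry. The class in (i) is invariant under shifts in $\tau$, so any solution in it is stationary.

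\hd{Existence} This is contained in the following lemma, which we will also need in Section \ref{S4}. We write $V_*:=1+G[F_*]$ and $\Gamma_*:=\Gamma_0[F_*]$.

\begin{lemma}\label{L3.1}
Let $\Theta_n$ be orbits with parameters $\beta_n\to0$, and let $\tau_n\to\infty$. At the times $\tau_n+\tau$ we have
\[
f_n\to F_*,\qquad V_{1,n}(\cdot,0)\to V_*,\qquad P_n\to DF_*(x_1),
\]
locally uniformly in $\tau\in\R$ and $x_1>0$, and for $P_n$ also uniformly in $m\le1$.
\end{lemma}

\begin{proof}
The $f_n$ are locally equi-Lipschitz in $(\tau,x)$, and $|f_n|\le2x$. So a subsequence converges locally uniformly to some $F$. By \eqref{2.Gb} and Lemma \ref{L2.2}(c), $\Gamma_n\to\Gamma_0[F]$ and $V_{1,n}(\cdot,0)\to1+G[F]$ locally uniformly. The $f_n'$ are locally bounded below, so the inverse functions converge as well.

By \eqref{2.zeta}, $\zeta_n(\tau,\vt)$ is the integral of $\Gamma_n$ along the trajectory over the last $S$ time units, up to an error $O(e^{-S/2})$ that is locally uniform. So $\zeta_n$ converges locally uniformly too. Thus $F$ is a $C^1$ solution to \eqref{1.4}, and \eqref{2.imp} gives \eqref{1.6}. This proves existence of $F_*$. By uniqueness, the whole sequence converges to it.

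Finally, apply \eqref{2.a} to the trajectory through a point with $m\le1$. At the time $\tau_0$ we have either $x_1=\beta_n$, or $\Theta_n=O(e^{-\tau_n})$ and $\tau_0$ is the initial time of the solution. In both cases $a(\tau_0)\to1$, by Stage 1 and \eqref{2.I1}. By \eqref{2.rel} and \eqref{2.G1}, the integral in \eqref{2.a} tends to $\int_0^\vt\Gamma_*\,d\vt'/\vt'=\zeta_*(\vt)$, where $\vt=F_*(x_1)$. So $P_n=a\Theta_n\to e^{-\zeta_*}F_*=DF_*$.
\end{proof}

\hd{The linearized equation} We have $V_*DF_*=F_*$, so $V_*=e^{\zeta_*}$ and $F_*$ is smooth on $\R^+$. With $\vt=F_*(x)$, \eqref{1.6} and the limits of \eqref{2.G1}, \eqref{2.G2}, and \eqref{2.G3} give
\begin{equation}\label{3.prof}
c\min\{\vt^2,\vt\}\le\Gamma_*\le4\vt,\qquad V_*\approx e^{4\vt},\qquad DF_*\approx\min\{x,(1+\log_+x)^{-1}\}.
\end{equation}

Let $g$ be as in (ii). We now allow constants to depend on $g$. After mollifying in time, we may assume that all time derivatives of $g$ obey the same bound as $g$. We have
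\[
|G[g]|\ls e^{-\tau/10}\min\{x^{5/4},(1+\log_+x)^{5/4}\}.
\]
So \eqref{1.7} shows that $Dg$ is continuous and obeys the same bound as $g$. Hence $G[g]$ is $C^1$, and then $g$ is $C^2$.

Let $\xi:=-g/DF_*$ and $h:=D\xi$. Using $V_*D^2F_*=(1-\Gamma_*)DF_*$, we find
\begin{equation}\label{3.xi}
\partial_\tau\xi+V_*D\xi=\Gamma_*\xi+G[g].
\end{equation}
Apply $D$ to this and use $D\Gamma_*=\Gamma_0[DF_*]$. We obtain
\begin{equation}\label{3.h}
\partial_\tau h+V_*Dh=\xi\,\Gamma_0[DF_*]-\Gamma_0[\xi DF_*]=\mathcal Kh,
\end{equation}
where
\[
\mathcal Kh(x):=\int_0^\infty|k_0(z)|\,DF_*(xz)\int_{\min\{x,xz\}}^{\max\{x,xz\}}h(y)\,\frac{dy}y\,dz .
\]
The operator $\mathcal K$ is positive and $\mathcal K1\ls1$. Taking $\xi=V_*$ in the second equality in \eqref{3.h} gives $\mathcal K\Gamma_*=V_*D\Gamma_*-\Gamma_*$. So $e^{-\tau}\Gamma_*$ is a positive solution to \eqref{3.h}. We will compare $h$ with it.

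By \eqref{3.xi} and \eqref{3.prof}, $|h|\ls e^{-\tau/10}\min\{x^{1/4},(1+\log_+x)^{1/4}\}$. Then $|\mathcal Kh|\ls e^{-\tau/10}\min\{\vt^{5/4},1\}$. Integrating \eqref{3.h} along characteristics, with $\vt$ as the space variable, gives
\[
h(\tau,\vt)=\int_0^\infty\mathcal Kh(\tau-s,\vt e^{-s})\,ds .
\]
There is no boundary term because $\frac14>\frac1{10}$. So $|h|\ls e^{-\tau/10}\min\{\vt^{5/4},\vt^{1/10}\}$. This improves the bound on $\mathcal Kh$ to $e^{-\tau/10}\min\{\vt^2,1\}$. Therefore
\[
|h|\ls e^{-\tau/10}\min\{\vt^2,\vt^{1/10}\},\qquad\text{and so}\qquad|h|\le C_1e^{-\tau/10}\Gamma_*
\]
for some $C_1$.

Fix $\tau_0<0$. The functions $\pm h-C_1e^{-\tau_0/10}e^{-(\tau-\tau_0)}\Gamma_*$ solve \eqref{3.h} and are non-positive at $\tau_0$. They are bounded above on $[\tau_0,0]\times\R^+$, since $\Gamma_*\ge c\vt$ for large $\vt$. Gronwall's inequality for the suprema of their positive parts shows that they stay non-positive. So $|h(\tau)|\le C_1e^{9\tau_0/10-\tau}\Gamma_*$, and $\tau_0\to-\infty$ gives $h\equiv0$. As $\xi\to0$ when $x\to0$, we get $g\equiv0$. This proves Theorem \ref{T2}.

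\section{Proof of Theorem \ref{T1}(ii,iii)}\label{S4}

Let $R_1$ be a large universal constant. Let $w(R):=R^{5/4}$ for $R\le R_1$, and let $w(R)$ be the multiple of $(\log R)^{1/4}R^{\beta/4}$ that makes $w$ continuous for $R\ge R_1$. Let $\tilde w(R):=R^{3/4}$ for $R\le1$ and $\tilde w:=w$ otherwise. Define
\[
W:=w(R)+\tilde w(R)m^{1/2},\qquad\|\phi\|_W:=\sup_\Omega|\phi|/W .
\]
By \eqref{2.imp}, $f(x)=x+O(x^{3/2})$ for $x\le1$. This, \eqref{2.f}, and \eqref{2.h} show that $\|\Theta(\tau)-\tilde\Theta(\tau)\|_W\ls L$ for any two orbits.

\begin{lemma}\label{L4.1}
There are $\beta_0>0$ and $C$ such that any two orbits with the same $\beta\le\beta_0$ satisfy
\[
\|\Theta(\tau)-\tilde\Theta(\tau)\|_W\le Ce^{-\tau/10}\|\Theta(0)-\tilde\Theta(0)\|_W\qquad\text{for all }\tau\ge0.
\]
\end{lemma}

\begin{proof}
Let $\phi:=\Theta-\tilde\Theta$, $N(\tau):=\|\phi(\tau)\|_W$, and $\delta V_i:=V_i-\tilde V_i$, where a tilde on $V_i,P,Q$ now refers to $\tilde\Theta$. Along the trajectories of $\Theta$,
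\begin{equation}\label{4.eq}
\dot\phi=\phi-\delta V_1\tilde P-\delta V_2\tilde Q .
\end{equation}

\hd{Damping} Let $b:=\tilde wm^{1/2}/W\ge m^{1/2}/(1+m^{1/2})$. We claim that for a small $c>0$,
\begin{equation}\label{4.damp}
\frac{\dot W}W\ge\frac65+\mathcal D,\qquad\mathcal D:=\begin{cases}c\,(bL/\beta+\log_+\log_+R)&\text{in the near zone,}\\ L/2&\text{in the far zone.}\end{cases}
\end{equation}
In the far zone this holds because $Rw'/w\ge\beta/4$, $\dot R/R\ge0.98\lambda$, and $\dot m/m\ge-L/50$.

In the near zone, the growth of $m$ contributes at least $cbL/\beta$, and $\dot R/R\ge V_1\ge-CL$. This suffices when $b\ge\frac1{100}$. Otherwise $m\le1$, and $V_1(x)\ge V_1(x_1,0)-CLb$ by Lemma \ref{L2.1}(i). Hence
\[
\dot W/W\ge0.99\,(Rw'/w)\,V_1(x_1,0)+cbL/\beta .
\]
By Lemma \ref{L2.2}(d), the first term is at least $1.23$ for $R\le R_1$, and at least $c\log\log R$ for $R>R_1$. So \eqref{4.damp} holds if $R_1$ is large.

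\hd{Sources} Lemma \ref{L2.1}(i) with $A=N\tilde w$ gives
\begin{equation}\label{4.dV}
|\delta V_1|\ls N\big(I(R)+\tilde wR^{-\beta}m^{1/2+\beta}\big),\qquad|\delta V_2|\ls N\big(\beta^{-5/4}+\tilde wR^{-\beta}m^{-1/6}\big),
\end{equation}
where $I(R):=\int_0^R\tilde w(s)s^{-1-\beta}ds$. For $R\le1$ we have $I\ls R^{3/4-\beta}$. For $R\ge1$ we have $I\ls\gamma^{-5/4}$ and $\gamma^{-1/4}E\ls w$. The three bounds on $\tilde P$ in Lemma \ref{L2.3} therefore give
\begin{equation}\label{4.S1}
|\delta V_1\tilde P|/W\ls N\min\{R^{2/5},1\}.
\end{equation}
The bound on $\tilde Q$ gives $|\delta V_2\tilde Q|/W\ls N(\beta^{-1/4}bE/\tilde w+\beta)$. The first term in the parenthesis is $O(\beta^{-1/4}b)$ in the near zone and $O(1)$ in the far zone. So it is $o(1)\mathcal D$ in both. Hence $z:=|\phi|/W$ satisfies
\begin{equation}\label{4.z}
\dot z\le-\left(\tfrac15+\mathcal D\right)z+|\delta V_1\tilde P|/W+o(1)(1+\mathcal D)N .
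\end{equation}
In particular, $N(\tau)\le Ce^{C\tau}N(0)$.

\hd{Passing to the limit} Assume that the lemma fails. Then there are $\beta_n\to0$, pairs of orbits, and finite time intervals $[0,T_n]$ on which the supremum of $e^{\tau/10}N(\tau)$ exceeds $nN(0)$. Let $\tau_n$ be a time at which half of this supremum is reached. The last estimate shows that $\tau_n\to\infty$. We shift $\tau_n$ to $0$ and divide $\phi$ and $\delta V_i$ by $N(\tau_n)$. This gives $\phi_n$ with
\[
\|\phi_n(0)\|_W=1,\qquad\|\phi_n(\tau)\|_W\le2e^{-\tau/10}\quad\text{for }\tau\in[-\tau_n,0].
\]
Let $H_n(\tau,x_1):=\delta V_1(\tau,x_1,0)$. By Lemma \ref{L2.1}(i), the $H_n$ are locally bounded and locally equi-H\"older in $x_1$, and $\delta V_1(\tau,x)=H_n(\tau,x_1)+O(m^{5/6})$ locally for $m\le1$. Along a subsequence, $H_n(\cdot,x_1)$ converges weak-$*$ in time, for every $x_1$, to some $H(\cdot,x_1)$.

Fix $\tau\le0$ and $x\in\Omega$, and follow the trajectory through $(\tau,x)$ backward for a fixed time $S$. It stays in the near zone, and $m$ decays at a rate comparable to $L/\beta_n$. By \eqref{2.sweep} and Lemma \ref{L3.1}, its first coordinate converges uniformly to the solution $Y$ of $Y'=V_*(Y)Y$ with $Y(\tau)=x_1$.

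Now integrate \eqref{4.eq} along this trajectory. By \eqref{4.dV}, the term $\delta V_2\tilde Q$ is $O(\beta_n^{-1/4}m^{1/2}+\beta_nm^{1/3})$, so its integral tends to $0$. The contribution of the time $\tau-S$ is in the limit $O(e^{S+S/10-5S/4})$, with a constant that depends on $(\tau,x_1)$. In the remaining term, $\tilde P\to DF_*$ by Lemma \ref{L3.1}. Taking $n\to\infty$ and then $S\to\infty$ yields
\[
\phi_n(\tau,x)\to g(\tau,x_1):=-\int_{-\infty}^\tau e^{\tau-\tau'}(H\,DF_*)(\tau',Y(\tau'))\,d\tau' .
\]
The limit is continuous and does not depend on $x_2$. Letting $x_2\to0$ in the bound on $\phi_n$ shows that $g$ obeys the bound in Theorem \ref{T2}(ii).

With $\beta=\beta_n$ and $x'=(x_1,0)$, we also have
\[
H_n(\tau,x_1)=\int_\Omega\left[\frac{4(2+\beta)y_1y_2}{|y|^{4+\beta}}-\frac{2y_2}{x_1}\left(\frac1{|y-x'|^{2+\beta}}-\frac1{|y+x'|^{2+\beta}}\right)\right]\phi_n(\tau,y)\,dy .
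\]
The bracket is $O(|y|^{-2-\beta})$ near $0$, $O(|y-x'|^{-1-\beta})$ near $x'$, and $O(|y|^{-4})$ at infinity. So dominated convergence applies. Integrating the limit in $y_2$ gives $H_n(\tau,\cdot)\to G[g(\tau)]$ for each $\tau$. Thus $H=G[g]$, and $g$ solves \eqref{1.7}. Theorem \ref{T2}(ii) gives $g\equiv0$. Therefore $H_n(\tau,\cdot)\to0$ locally uniformly for each $\tau\le0$.

\hd{The contradiction} Let $\eps>0$. By \eqref{4.S1} and \eqref{4.damp}, there is $R_2=R_2(\eps)$ such that for large $n$ we have $|\delta V_1\tilde P|/W\le\eps(1+\mathcal D)\|\phi_n\|_W$ outside the set
\[
\{R_2^{-1}\le R\le R_2,\ m\le\beta_n^{1/2}\}.
\]
Inside this set the same quantity is at most some $\eps_n(\tau)$, where $\eps_n\to0$ pointwise and boundedly on compact time intervals. Integrating \eqref{4.z} over $[-S,0]$ gives
\[
1=\|\phi_n(0)\|_W\le2e^{-S/10}+C(\eps+o(1))e^{S/10}+\int_{-S}^0\eps_n(\tau)\,d\tau .
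\]
This is false if we first take $S$ large, then $\eps$ small, and then $n$ large.
\end{proof}

From now on $\beta\le\beta_0$ is fixed, and constants may depend on $\beta$ and $\theta_0$.

\hd{The profile} Apply Lemma \ref{L4.1} to an orbit and its time shifts. It shows that there is $\Theta_\alpha$ with $\|\Theta(\tau)-\Theta_\alpha\|_W\ls e^{-\tau/10}$. Applied to two different orbits, it shows that $\Theta_\alpha$ does not depend on $\theta_0$. We have $\Theta_\alpha(x_1,0)=x_1+O(x_1^{3/2})$ for small $x_1$, so $\Theta_\alpha\not\equiv0$.

The velocities converge locally uniformly in $\Omega$ by Lemma \ref{L2.1}(i), and $|\lambda(\tau)-\lambda_\alpha|\ls e^{-\tau/10}$, where $\lambda_\alpha$ belongs to $\Theta_\alpha$. The function $\Theta_\alpha$ is locally Lipschitz in $\Omega$ by \eqref{H1}, and it is a stationary solution to \eqref{2.eq}. Let
\[
p:=\frac1{1+\lambda_\alpha}.
\]
Lemma \ref{L2.2}(b) gives $p=(1+o(1))\beta/\log\frac1\beta$, as claimed. Undoing the rescaling shows that
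\[
l(t)^p\,\Theta_\alpha\big(x/l(t)\big),\qquad l(t):=\left(\frac{\beta-p}p\,(T-t)\right)^{1/(\beta-p)},
\]
solves \eqref{1.1} almost everywhere. Lemma \ref{L3.1} and \eqref{2.h} show that $\Theta_\alpha(x)\to F_*(x_1)$ on $\Omega$ as $\alpha\to0$.

For the solution $\theta$, the equation $\frac d{d\tau}\log\ell=-1-\lambda$ gives $\ell\sim c'e^{-\tau/p}$ for some $c'>0$. Hence
\[
T-t=\int_\tau^\infty e^{\tau'}\ell^\beta\,d\tau'\sim\frac p{\beta-p}\,e^\tau\ell^\beta .
\]
This yields the asymptotics of $\ell$ and $\kappa:=e^{-\tau}$ in (ii). It also yields the limit of $(T-t)\partial_1u_1(t,0)$, because $\partial_1u_1(t,0)=-\lambda e^{-\tau}\ell^{-\beta}$ and $p\lambda_\alpha=1-p$. The convergence to $\Theta_\alpha$ is locally uniform up to the axis $x_1=0$ thanks to the uniform H\"older bound that we prove next.

\hd{The cusp} Let $n_1:=(x_1/R)^\beta$ and $n_2:=m^{1/2}$. We claim that at all times
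\begin{equation}\label{4.grad}
|P|\ls R^pn_1,\qquad|Q|\ls R^pn_2 .
\end{equation}
In the near zone this follows from \eqref{H1}. Consider a trajectory in the support of $\Theta$, and let $\tau_0\ge0$ be its first time in the far zone, so that $R(\tau_0)\approx1$. By Lemma \ref{L2.2}(b), the functions $\rho$, $v_i$, and $\lambda-\lambda_\alpha$ have uniformly bounded integrals along it for $\tau\ge\tau_0$. Therefore
\begin{equation}\label{4.traj}
x_i(\tau)\approx x_i(\tau_0)\,e^{(\tau-\tau_0)/p},
\end{equation}
and $n_1,n_2$ change by bounded factors only. Lemma \ref{L2.1}(iii) gives $|D_1v_2|\ls\rho n_1/n_2$ and $|D_2v_1|\ls\rho n_2/n_1$. So \eqref{2.PQ} and Gronwall's inequality yield $|P|/n_1+|Q|/n_2\ls e^{\tau-\tau_0}\approx R^p$. This proves \eqref{4.grad}.

Since $e^{-\tau}\approx\ell^p$, the bounds \eqref{4.grad} hold for $\theta$ as well, uniformly in $t<T$. So on $\Omega$,
\[
|\partial_1\theta|\ls x_1^{p-1},\qquad|\partial_2\theta|\ls x_1^{p-1/2}\min\{x_1,x_2\}^{-1/2}.
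\]
The first bound controls horizontal increments of length $s$ by $Cs^p$, and it gives $|\theta|\ls x_1^p$. The latter controls vertical increments of length $s\ge x_1$ by $Cs^p$. The second bound controls vertical increments of length $s\le x_1$ by $Cx_1^{p-1/2}s^{1/2}\le Cs^p$. Hence $\theta(t)$ is bounded in $C^p$, and so is $\Theta(\tau)$ in the $C^p$ seminorm. As $u$ is bounded, $\theta(t)$ converges uniformly as $t\to T$.

Finally, fix a small $x_1>0$. For $t$ close to $T$, the boundary point $x_1/\ell$ lies in the far zone. The estimate \eqref{4.traj} also holds on the boundary. It shows that the trajectory through this point was not in the far zone at time $0$, so it crossed $R_\beta$ at some time $\tau_0>0$. There $f\approx1$ by Lemma \ref{L2.2}(a). Hence $f(\tau,x_1/\ell)\approx e^{\tau-\tau_0}\approx(x_1/\ell)^p$, which means that $\theta(t,x_1,0)\approx x_1^p$. Letting $t\to T$ finishes the proof of Theorem \ref{T1}.

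\end{document}
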